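\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{mainth}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{mainprob}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Solvable groups and lawless groups with the same Cayley graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group quasi-isometric to a solvable group need not satisfy any law. More precisely, we construct a finitely generated solvable group $G$ and continuum many pairwise non-isomorphic groups that have the same Cayley graph as $G$ and in which no non-trivial normal subgroup satisfies a law. We also construct a torsion-free solvable group that is bi-Lipschitz equivalent to a torsion-free group satisfying no law.
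\end{abstract}

\maketitle

\section*{Introduction and main results}

A basic task of geometric group theory is to decide which algebraic properties of a finitely generated group can be read off from its word metric. By Gromov's theorem \cite{Gr}, a group quasi-isometric to a nilpotent group is virtually nilpotent. The analogous statement for polycyclic groups was recently announced in \cite{OA}.

For solvable groups it is false. Let us say that two groups {\em share a Cayley graph} if their unlabelled Cayley graphs are isomorphic for suitable finite generating sets. Such groups are bi-Lipschitz equivalent, hence quasi-isometric. A.~Dyubina \cite{Dy} observed that $F\wr\IZ$ and $F'\wr\IZ$ share a Cayley graph whenever $F$ and $F'$ are finite groups of the same order. Taking $F=C_{60}$ and $F'=A_5$, she obtained a metabelian group quasi-isometric to a group that is not virtually solvable.

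In this example something of solvability survives. We recall that a group satisfies a {\em law} if some non-trivial element of a free group evaluates to $1$ on every tuple of its elements. Otherwise the group is {\em lawless}. Solvable groups satisfy laws, and $A_5\wr\IZ$ satisfies the law $[x,y]^{30}=1$. Iterating Dyubina's construction does not help, since a wreath product of two groups satisfying laws again satisfies a law. There are also geometric constraints. For instance, a finitely generated group that satisfies a law and is not virtually cyclic has no cut points in its asymptotic cones \cite{DS}, and this property passes to all groups quasi-isometric to it. This leads to the following problem, which to our knowledge has remained open.

\begin{mainprob}\label{prob1}
Does every finitely generated group that is quasi-isometric to a solvable group satisfy some law?
\end{mainprob}

We show that the answer is negative, even for groups that share a Cayley graph. Let $p$ be a prime and let $\lambda$ be a non-zero element of $\IF_p[[t]]$. Denote by $H_\lambda$ the group of bijections of the field $\IF_p((t))$ generated by the three maps
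$$x\mapsto x+1,\qquad x\mapsto tx,\qquad
x\mapsto\begin{cases}x+\lambda&\mbox{if }x\in\IF_p[[t]],\\ x&\mbox{otherwise.}\end{cases}$$

\begin{mainth}\label{t1}
For every prime $p$ there is a finitely generated group $G$, solvable of derived length at most $3$ and satisfying the law $[x,y]^{p^2}=1$, such that
\begin{enumerate}
\item each group $H_\lambda$ shares a Cayley graph with $G$;
\item each non-trivial normal subgroup of $H_\lambda$ is lawless;
\item the groups $H_\lambda$ fall into continuum many isomorphism classes.
\end{enumerate}
\end{mainth}

The groups in Theorem~\ref{t1} have torsion, but torsion is not the cause of the phenomenon.

\begin{mainth}\label{t2}
There is a finitely generated torsion-free solvable group of derived length at most $3$ which is bi-Lipschitz equivalent to a finitely generated torsion-free lawless group.
\end{mainth}

The lawless group can also be made to contain finite subgroups that are very far from solvable.

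\begin{mainth}\label{t3}
For every $n$ there is a finitely generated group that shares a Cayley graph with a solvable group of derived length at most $3$ and contains every finite group whose composition factors have order at most $n$.
\end{mainth}

Keller \cite{Ke} proved that solvable groups are uniformly amenable and that uniformly amenable groups satisfy laws. So Theorem~\ref{t2} implies

\begin{maincor}\label{c1}
Neither satisfying a law nor uniform amenability is a quasi-isometry invariant, even among finitely generated torsion-free amenable groups.
\end{maincor}

A finitely generated group is a cocompact lattice in the automorphism group of its Cayley graph. So Theorem~\ref{t1} implies

\begin{maincor}\label{c2}
There is a locally compact group with two cocompact lattices, one solvable and the other lawless.
\end{maincor}

Our approach comes from the work of Banakh, Higes and Zarichnyi \cite{BHZ} on the coarse classification of countable abelian groups. They showed that every countable locally finite group, however non-commutative, is bijectively coarsely equivalent to a direct sum of cyclic groups. They also split a group coarsely as the product of a subgroup $P$ and its coset space, by choosing coset representatives recursively inside the quasi-centralizer of $P$; see \cite[\S\S1,2,5]{BHZ}. The first result says that a lawless locally finite group is coarsely abelian. To obtain finitely generated examples we need such an equivalence that is compatible with the action of a finitely generated group $B$. The natural equivalence moves the cosets of a subgroup $P\subset B$, and we use a variant of the second result to lift this movement to $B$ with bounded distortion.

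The closest earlier construction known to us is due to Le Boudec \cite{LB}; see also \cite{Co}. He embedded groups acting on a tree with almost prescribed local action as lattices in locally compact wreath products, by recording their local permutations in lamps. We use the same device, most visibly in Section~\ref{s7}. His groups are non-amenable, and the passage to solvable groups rests on Section~\ref{s2}. The twisted multiplication of Section~\ref{s3} is of the kind studied in the theory of braces \cite{Ru}. It is known from \cite{GV} that such a twisting can leave the Cayley graph of a free abelian group unchanged. Akhmedov \cite{Ak} obtained non-rigidity results for algebraic properties by perturbing wreath products in a different way. As far as we know, his method needs a non-amenable base group and does not apply to Problem~\ref{prob1}. We make no claim of priority for the non-invariance of laws among non-amenable groups.

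Theorems~\ref{t1} and \ref{t2} are proved in Section~\ref{s6}, and Theorem~\ref{t3} in Section~\ref{s7}.

\subsection*{Standard notations and conventions}
By $C_n$ we denote the cyclic group of order $n$, and by $\mathbf Z_p$ the ring of $p$-adic integers. Maps are composed from right to left. For a finite subset $S$ of a group $G$, the graph $\Cay(G,S)$ has vertex set $G$ and edges $\{g,gs\}$ with $s\in S$. It is connected if and only if $S$ generates $G$.

For a group $A$ and a set $T$, let $A^{(T)}$ be the set of finitely supported functions $T\to A$. By $\mathbf 1$ we denote the trivial function, and by $\delta_v^a$ the function equal to $a$ at $v$ and to $1$ elsewhere. If a group $B$ acts on $T$, we put $({}^bf)(v)=f(b^{-1}v)$. The wreath product $A\wr_TB$ is the semidirect product $A^{(T)}\rtimes B$, where $A^{(T)}$ has the pointwise multiplication.

\section{Lifting permutations of homogeneous spaces}\label{s1}

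Let $P$ be a subgroup of a group $B$ and let $s:B/P\to B$ be a section of the quotient map. Each $b\in B$ can be uniquely written as $b=s(v)u$ with $v\in B/P$ and $u\in P$. So each permutation $\theta$ of $B/P$ lifts to the permutation
$$\hat\theta:B\to B,\qquad \hat\theta(s(v)u)=s(\theta v)u.$$
The following properties are immediate from the definition.

\begin{lemma}\label{l1}
For any permutations $\theta,\eta$ of $B/P$ and any $b\in B$:
\begin{enumerate}
\item $\widehat{\theta\eta}=\hat\theta\hat\eta$;
\item $\hat\theta(b)P=\theta(bP)$;
\item $\hat\theta(b)=b$ if $\theta$ fixes the coset $bP$.
\end{enumerate}
\end{lemma}

The distortion of $\hat\theta$ is governed by the {\em defects}
$$k_\theta(v,w)=\big(s(\theta v)^{-1}s(\theta w)\big)\cdot\big(s(v)^{-1}s(w)\big)^{-1},\qquad v,w\in B/P.$$

\begin{lemma}\label{l2}
Let $b=s(v)u$, $g\in B$ and $w=bgP$. Then
$$\hat\theta(bg)=\hat\theta(b)\cdot u^{-1}k_\theta(v,w)u\cdot g.$$
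\end{lemma}

\begin{proof}
Put $k=k_\theta(v,w)$. Then $s(\theta w)s(w)^{-1}=s(\theta v)\,k\,s(v)^{-1}$, and hence
$$\hat\theta(bg)=s(\theta w)s(w)^{-1}bg=s(\theta v)\,k\,ug=\hat\theta(b)\,u^{-1}ku\,g.$$
\end{proof}

So $\hat\theta$ is Lipschitz as soon as its defects along the edges of a Cayley graph of $B$ form a finite subset of the quasi-centralizer
$$Q(P)=\big\{k\in B:\{u^{-1}ku:u\in P\}\mbox{ is finite}\big\}.$$
This is the mechanism behind the factorization theorem of \cite[\S5]{BHZ}. The difference is that here the values of $s$ need not lie in $Q(P)$. Only the defects do.

\section{A selection result for two affine groups}\label{s2}

Fix a prime $p$. We treat two cases simultaneously:
\begin{itemize}
\item[(I)] $\OO=\IF_p[[t]]$, $\pi=t$, and $M=\IF_p[t,t^{-1}]$;
\item[(II)] $\OO=\mathbf Z_p$, $\pi=p$, and $M=\IZ[1/p]$.
\end{itemize}
In both cases $K=\OO[1/\pi]$ is a complete ultrametric field and $M$ is dense in $K$. Let $D=\{0,1,\dots,p-1\}\subset M$. In case (I) the set $D$ is the subfield $\IF_p$. Every $x\in K$ has a unique expansion $x=\sum_i x_i\pi^i$ with digits $x_i\in D$ that vanish for all sufficiently negative $i$.

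Let $B$ be the group of affine maps $x\mapsto\pi^nx+m$ of $K$ with $m\in M$ and $n\in\IZ$. We denote such a map by $(m,n)$, so that
$$(m,n)(m',n')=(m+\pi^nm',n+n').$$
The group $B$ is metabelian and is generated by the set
$$S=\{(c,1):c\in D\}.$$
It is the lamplighter group $C_p\wr\IZ$ in case (I), and the Baumslag--Solitar group $BS(1,p)$ in case (II).

Let $T$ be the set of all balls $v=x+\pi^n\OO$ in $K$. We call $\ell(v)=n$ the {\em level} of $v$. The $p$ balls of level $\ell(v)+1$ contained in $v$ are the {\em children} of $v$. The group $B$ acts transitively on $T$. The stabilizer of the ball $o=\OO$ is the group of translations
$$P=\{(m,0):m\in M\cap\OO\},$$
and we identify $T$ with $B/P$.

By an {\em isometry} we mean a bijective isometry of $K$. Each isometry permutes $T$, preserves levels, and maps the children of a ball onto the children of its image.

We now select coset representatives digit by digit. For a ball $v\in T$ and any $x\in v$ put
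$$s(v)=\Big(\sum_{i<\ell(v)}x_i\pi^i,\ \ell(v)\Big).$$
This element does not depend on $x$, and $s(v)o=v$. If $w$ is a child of $v$, then
\begin{equation}\label{eq1}
s(w)=s(v)\cdot(e,1)\quad\mbox{for some }e\in D.
\end{equation}
From now on, lifts $\hat\theta$ are taken with respect to this section.

\begin{proposition}\label{p1}
There is a constant $L$ such that for every isometry $\theta$ the lift $\hat\theta$ maps the ends of each edge of $\Cay(B,S)$ to vertices at distance at most $L$. In case {\rm(I)} the lift $\hat\theta$ is an automorphism of $\Cay(B,S)$.
\end{proposition}

\begin{proof}
Take $b\in B$ and $g=(c,1)\in S$. The ball $w=bgo$ is a child of $v=bo$, so $\theta w$ is a child of $\theta v$. By (\ref{eq1}) there are $e,e'\in D$ with
$$k_\theta(v,w)=(e',1)(e,1)^{-1}=(e'-e,0).$$
This defect is a translation, so it centralizes $P$. Lemma~\ref{l2} gives
$$\hat\theta(bg)=\hat\theta(b)\cdot(e'-e,0)(c,1)=\hat\theta(b)\cdot(c+e'-e,1).$$
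The last factor ranges over a finite set that does not depend on $\theta$ or $b$. This yields the constant $L$.

In case (I) the set $D$ is an additive group, so the last factor belongs to $S$. Thus $\hat\theta$ maps edges to edges. The same is true of its inverse, which is the lift of $\theta^{-1}$.
\end{proof}

\section{Deformations of wreath products}\label{s3}

Let $A$ be a finitely generated group and let $\rho:A\to\OO$ be a homomorphism into the additive group of $\OO$. To each $f\in A^{(T)}$ we assign the map
\begin{equation}\label{eq2}
\theta_f:K\to K,\qquad \theta_f(x)=x+\sum_{v\in T,\ x\in v}\rho(f(v))\,\pi^{\ell(v)}.
\end{equation}
Only finitely many terms of the sum are non-zero.

\begin{lemma}\label{l3}
The map $\theta_f$ is an isometry. If a ball $v$ is maximal under inclusion in the support of $f$, then $\theta_fv=v$.
\end{lemma}

\begin{proof}
Put $F(x)=\theta_f(x)-x$. Take distinct points $x,y\in K$ with $|x-y|=|\pi|^n$. Each ball that contains exactly one of them has level at least $n+1$. Hence
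$$|F(x)-F(y)|\le|\pi|\cdot|x-y|.$$
By the ultrametric inequality, $\theta_f$ preserves distances. It is surjective because for each $z\in K$ the contraction $x\mapsto z-F(x)$ has a fixed point.

Let $v$ be maximal in the support of $f$ and let $x\in v$. Every ball of the support that contains $x$ lies in $v$. So $F(x)\in\pi^{\ell(v)}\OO$, which means that $\theta_f(x)\in v$.
\end{proof}

Define a new multiplication on $A^{(T)}$ by
$$(f*g)(v)=f(v)\cdot g(\theta_fv).$$

\begin{lemma}\label{l4}
For all $f,g\in A^{(T)}$ and $b\in B$ we have
$$\theta_{f*g}=\theta_g\theta_f\qquad\mbox{and}\qquad\theta_{{}^bf}=b\,\theta_f\,b^{-1}.$$
The set $N_\rho=(A^{(T)},*)$ is a group, and $B$ acts on it by the automorphisms $f\mapsto{}^bf$.
\end{lemma}

\begin{proof}
The isometry $\theta_f$ maps the balls containing $x$ bijectively onto the balls containing $\theta_f(x)$ and preserves their levels. Therefore
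\begin{align*}
\theta_{f*g}(x)&=\theta_f(x)+\sum_{v\ni x}\rho(g(\theta_fv))\,\pi^{\ell(v)}\\
&=\theta_f(x)+\sum_{w\ni\theta_f(x)}\rho(g(w))\,\pi^{\ell(w)}=\theta_g(\theta_f(x)).
\end{align*}
It follows that both $(f*g)*h$ and $f*(g*h)$ take the value $f(v)\,g(\theta_fv)\,h(\theta_g\theta_fv)$ at $v$. So $*$ is associative. The function $\mathbf 1$ is neutral, and $w\mapsto f(\theta_f^{-1}w)^{-1}$ is a right inverse of $f$. Thus $N_\rho$ is a group.

An element $b=(m,n)$ raises all levels by $n$ and multiplies differences of points by $\pi^n$. Hence
$$\theta_{{}^bf}(bx)=bx+\sum_{v\ni x}\rho(f(v))\,\pi^{\ell(v)+n}=b\,\theta_f(x).$$
Consequently $({}^bf*{}^bg)(bv)=f(v)\,g(\theta_fv)=(f*g)(v)$, which says that ${}^bf*{}^bg={}^b(f*g)$.
\end{proof}

We can therefore form the semidirect product
$$\Gamma_\rho=N_\rho\rtimes B,\qquad (f,b)(g,b')=(f*{}^bg,\ bb').$$
For $\rho=0$ all the maps $\theta_f$ are trivial, so
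$$\Gamma_0=A\wr_TB.$$
By Lemma~\ref{l4}, the formula
\begin{equation}\label{eq3}
\Psi(f,b)=\theta_f^{-1}b
\end{equation}
defines a homomorphism from $\Gamma_\rho$ to the group of homeomorphisms of $K$.

\section{The geometry of the deformations}\label{s4}

All the groups $\Gamma_\rho$ have the same underlying set $A^{(T)}\times B$. Fix a finite generating set $S_A$ of $A$ and put
$$\Sigma=\{(\mathbf 1,g):g\in S\}\cup\{(\delta_o^a,1):a\in S_A\}.$$
Since $B$ is transitive on $T$, the set $\Sigma$ generates $\Gamma_0$.

\begin{theorem}\label{t4}
For every $\rho$ the set $\Sigma$ generates $\Gamma_\rho$, and the map
$$\Phi:\Gamma_\rho\to\Gamma_0,\qquad\Phi(f,b)=\big(f,\ \hat\theta_f^{-1}(b)\big),$$
is a bi-Lipschitz bijection. In case {\rm(I)} it is an isomorphism of $\Cay(\Gamma_\rho,\Sigma)$ onto $\Cay(\Gamma_0,\Sigma)$.
\end{theorem}

\begin{proof}
The map $\Phi$ is bijective, with inverse $(f,b)\mapsto(f,\hat\theta_f(b))$. We examine the two kinds of edges.

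1. In both groups, right multiplication by $(\mathbf 1,g)$ sends $(f,b)$ to $(f,bg)$. So for each $f$ the corresponding edges turn $\{f\}\times B$ into a copy of $\Cay(B,S)$. On this copy $\Phi$ and $\Phi^{-1}$ are lifts of isometries. By Proposition~\ref{p1}, both maps send the ends of such an edge to vertices joined by at most $L$ edges of the same kind. In case (I) they send edges to edges.

2. We claim that $\Phi$ commutes with right multiplication by $(\delta_o^a,1)$. Take $(f,b)\in\Gamma_\rho$ and put
$$v=bo,\qquad \delta=\delta_v^a,\qquad b^*=\hat\theta_f^{-1}(b).$$
Then $\Phi(f,b)=(f,b^*)$, and $b^*o=\theta_f^{-1}v$ by Lemma~\ref{l1}(2). In the group $\Gamma_\rho$ we have
$$(f,b)(\delta_o^a,1)=(f*\delta,\ b).$$
By the definition of $*$, the function $f*\delta$ is the pointwise product $f\cdot\delta^a_{b^*o}$. Next, $\theta_\delta$ fixes the ball $v=bo$ by Lemma~\ref{l3}. So Lemmas~\ref{l4} and \ref{l1} give
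$$\hat\theta_{f*\delta}^{-1}(b)=\hat\theta_f^{-1}\big(\hat\theta_\delta^{-1}(b)\big)=\hat\theta_f^{-1}(b)=b^*.$$
Therefore
$$\Phi(f*\delta,\ b)=(f\cdot\delta^a_{b^*o},\ b^*),$$
and this is the product of $(f,b^*)$ and $(\delta_o^a,1)$ in $\Gamma_0$. The claim is proved. It shows that $\Phi$ and $\Phi^{-1}$ send edges of the second kind to edges.

Since $\Cay(\Gamma_0,\Sigma)$ is connected, the two steps show that $\Cay(\Gamma_\rho,\Sigma)$ is connected as well. They also show that $\Phi$ and $\Phi^{-1}$ are Lipschitz, and that in case (I) they are graph isomorphisms.
\end{proof}

\section{The algebra of the deformations}\label{s5}

We shall use the following criterion of Ab\'ert \cite{Ab}.

\begin{theorem}[Ab\'ert]\label{t5}
Let a group act on a non-empty set $X$. Assume that for every finite $Y\subset X$ and every $x\in X\setminus Y$ some element of the group fixes $Y$ pointwise and moves $x$. Then the group is lawless.
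\end{theorem}

Assume that $\rho\ne0$, and fix $a\in A$ with $\lambda=\rho(a)\ne0$. For $w\in T$ put $\tau_w=\theta_{\delta_w^a}$. This isometry adds $\lambda\pi^{\ell(w)}$ to each point of $w$ and fixes all other points. It belongs to $\Psi(\Gamma_\rho)$.

\begin{proposition}\label{p2}
If $\rho\ne0$, then every non-trivial normal subgroup of $\Psi(\Gamma_\rho)$ is lawless. In particular, $\Gamma_\rho$ is lawless.
\end{proposition}

\begin{proof}
Let $Q$ be a normal subgroup containing an element $q\ne\id$. Since $q$ is a homeomorphism, there is a ball $v$ with $qv\cap v=\emptyset$. For each ball $w\subset v$ the commutator $\tau_w\cdot q\tau_w^{-1}q^{-1}$ lies in $Q$. Its second factor is supported in $qv$. So the commutator preserves $v$ and coincides with $\tau_w$ on $v$.

Consider the action on $v$ of the stabilizer of $v$ in $Q$. Given a finite set $Y\subset v$ and a point $x\in v\setminus Y$, choose a ball $w\subset v$ that contains $x$ and misses $Y$. The corresponding commutator fixes $Y$ pointwise and moves $x$. By Theorem~\ref{t5} the stabilizer is lawless, and hence so is $Q$.

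Finally, a law of $\Gamma_\rho$ would hold in its quotient $\Psi(\Gamma_\rho)$.
\end{proof}

\begin{lemma}\label{l5}
In case {\rm(I)}, if $A=C_p$ and $\rho\ne0$, then $\Psi$ is injective.
\end{lemma}

\begin{proof}
Assume that $\theta_f^{-1}b=\id$. The map $\theta_f$ is the identity outside a finite union of balls, and $b$ is affine. Hence $b=1$ and $\theta_f=\id$.

Suppose that $f\ne\mathbf 1$. Choose a ball $v$ that is maximal in the support of $f$, and a point $x\in v$. All non-zero values of $\rho$ have the form $c\lambda$ with $c\in\IF_p\setminus\{0\}$, so they have the same absolute value. In the sum (\ref{eq2}) the term corresponding to $v$ is therefore strictly larger than all other terms. Thus $\theta_f(x)\ne x$, a contradiction.
\end{proof}

\begin{lemma}\label{l6}
In case {\rm(II)}, if $A$ is torsion-free, then $\Gamma_\rho$ is torsion-free for every $\rho$.
\end{lemma}

\begin{proof}
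The group $B=\IZ[1/p]\rtimes\IZ$ is torsion-free, so it suffices to consider $N_\rho$. Take $f\ne\mathbf 1$ and a ball $v$ that is maximal in its support. By Lemma~\ref{l3}, $\theta_fv=v$. So for every $k\ge1$ the $k$-th power of $f$ in $N_\rho$ takes the value $f(v)^k\ne1$ at $v$.
\end{proof}

\section{The proofs of Theorems~\ref{t1} and \ref{t2}}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t1}]
Consider case (I), let $A=C_p$ be generated by $a$, and put
$$G=\Gamma_0=C_p\wr_TB.$$
This group is an extension of an abelian group by a metabelian group, so its derived length is at most $3$. Its commutators lie in the subgroup $C_p^{(T)}\rtimes M$, which is an extension of one group of exponent $p$ by another. Hence $G$ satisfies the law $[x,y]^{p^2}=1$.

Given a non-zero $\lambda\in\OO$, define $\rho$ by $\rho(a)=\lambda$. By Theorem~\ref{t4} and formula (\ref{eq3}), the group $\Psi(\Gamma_\rho)$ is generated by $B$ and $\tau_o$. The group $B$ is generated by $x\mapsto x+1$ and $x\mapsto tx$, and $\tau_o$ is the third generator of $H_\lambda$. So $\Psi(\Gamma_\rho)=H_\lambda$, and Lemma~\ref{l5} gives $H_\lambda\cong\Gamma_\rho$. Now item (1) follows from Theorem~\ref{t4} and item (2) from Proposition~\ref{p2}.

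To prove item (3), note that $\tau_w=s(w)\tau_os(w)^{-1}$. So $\tau_w$ is given by a word in the three generators of $H_\lambda$ that does not depend on $\lambda$. Distinct balls $w$ give distinct maps $\tau_w$. For every ball $w\subset o$ the group $H_\lambda$ satisfies the relation
$$\tau_o\tau_w\tau_o^{-1}=\tau_{w+\lambda}.$$
If $\mu\ne\lambda$ and $w$ is so small that $w+\mu\ne w+\lambda$, then this relation fails in $H_\mu$. Thus $\lambda$ is determined by the relations between the three generators. A countable group has only countably many triples of elements. Hence each isomorphism class contains $H_\lambda$ for at most countably many $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Consider case (II), let $A=\IZ$, and let $\rho:\IZ\to\mathbf Z_p$ be the inclusion. The group $\Gamma_0=\IZ\wr_TBS(1,p)$ is solvable of derived length at most $3$. The group $\Gamma_\rho$ is lawless by Proposition~\ref{p2}. Both groups are torsion-free by Lemma~\ref{l6}. By Theorem~\ref{t4} they are finitely generated and bi-Lipschitz equivalent.
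\end{proof}

\section{The proof of Theorem~\ref{t3}}\label{s7}

We work in case (I) with a prime $p\ge n$. The children of a ball $v$ are labelled by $\IF_p$, according to the digit of index $\ell(v)$ of their points. An isometry $\theta$ maps the children of $v$ onto the children of $\theta v$, and so determines a {\em local permutation} $\theta_{(v)}\in\Sym(\IF_p)$. These permutations satisfy
\begin{equation}\label{eq4}
(\theta\eta)_{(v)}=\theta_{(\eta v)}\,\eta_{(v)}.
\end{equation}
If $v_i$ is the ball of level $i$ containing $x$, then the $i$-th digit of $\theta(x)$ is $\theta_{(v_i)}(x_i)$. So an isometry is determined by its local permutations. The same formula shows that every finitely supported family of permutations arises from an isometry.

Let $W$ be the group of isometries with only finitely many non-trivial local permutations. For $\theta\in W$ define $f_\theta\in\Sym(\IF_p)^{(T)}$ by
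$$f_\theta(v)=(\theta^{-1})_{(v)}.$$
By the preceding paragraph, $\theta\mapsto f_\theta$ is a bijection of $W$ onto $\Sym(\IF_p)^{(T)}$. For $v\in T$ let $W_v\cong\Sym(\IF_p)$ be the subgroup of $W$ consisting of the elements whose local permutations are trivial outside $v\in T$, that is, at every ball other than $v$. The elements of $W_v$ fix the ball $v$.

An element $b\in B$ maps the children of $v$ to the children of $bv$ by a translation of labels that depends only on $\ell(v)$. Since isometries preserve levels, the local permutation of $b\theta b^{-1}$ at $bv$ is conjugate to $\theta_{(v)}$. Hence $B$ normalizes $W$, and $bW_ob^{-1}=W_{bo}$. Put
$$H=W\rtimes B,\qquad G=C_{p!}\wr_TB.$$
The group $G$ is solvable of derived length at most $3$. In $H$ consider the set formed by $S$ and the non-trivial elements of $W_o$. In $G$ consider the generating set formed by $S$ and the functions $\delta_o^a$ with $a\ne1$.

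Identify the sets $\Sym(\IF_p)$ and $C_{p!}$ by a bijection that matches their neutral elements. We get a bijection
$$\Phi:H\to G,\qquad\Phi(\theta,b)=(f_\theta,\ \hat\theta(b)).$$
By Proposition~\ref{p1}, $\Phi$ matches the edges coming from $S$ in the two Cayley graphs.

The remaining neighbours of $(\theta,b)$ in $H$ are the points $(\theta\beta,b)$ with $\beta\in W_{bo}\setminus\{\id\}$. Since $\beta$ fixes $bo$, Lemma~\ref{l1} gives $\widehat{\theta\beta}(b)=\hat\theta(b)$. By (\ref{eq4}),
$$f_{\theta\beta}(v)=(\beta^{-1})_{(\theta^{-1}v)}\cdot f_\theta(v).$$
So $f_{\theta\beta}$ differs from $f_\theta$ only at the ball $\theta(bo)=\hat\theta(b)o$. As $\beta$ varies, the value at this ball runs through all permutations other than the original one. Thus the images of these neighbours are exactly the remaining neighbours of $\Phi(\theta,b)$ in $G$. Consequently $\Phi$ is an isomorphism of Cayley graphs, and in particular $H$ is finitely generated.

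Finally, let $F$ be a finite group with a composition series $F=F_0\supset\dots\supset F_k=\{1\}$ whose factors have orders $n_1,\dots,n_k\le n$. The group $F$ acts faithfully on the rooted tree of cosets of the subgroups $F_i$. So it embeds into $\Sym(n_k)\wr\dots\wr\Sym(n_1)$, and hence into the $k$-fold iterated permutational wreath product of $\Sym(\IF_p)$. The latter is the subgroup of $W$ whose non-trivial local permutations occur only at balls $v\subset o$ with $\ell(v)<k$. This completes the proof. \qed

\section{Some open problems}

We close with several related questions that our construction does not settle. The solvable groups above need one abelian layer for the lamps and two more for the action on the tree of balls. For abelian groups Problem~\ref{prob1} has a positive answer by Gromov's theorem. So only one derived length remains.

\begin{problem}
Does every group quasi-isometric to a finitely generated metabelian group satisfy a law?
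\end{problem}

Our examples are modelled on wreath products, and they give no information about finitely presented groups.

\begin{problem}
Can a finitely presented solvable group be quasi-isometric to a lawless group?
\end{problem}

The proof uses an element of $B$ that maps a ball properly into itself, and such an element has infinite order. So the method does not apply to Burnside laws.

\begin{problem}
Can a finitely generated group of finite exponent be quasi-isometric to a lawless group?
\end{problem}

\end{document}
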